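\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbb{G}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Cr}{\mathrm{C}_\mathrm{r}}
\newcommand{\CstarU}{\mathrm{C}^*_\mathrm{u}}
\newcommand{\omin}{\otimes_\mathrm{min}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
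\DeclareMathOperator{\supp}{supp}

\title[Property A for quantum groups]
{Exactness and property A for discrete quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study an analogue of Yu's property A for discrete quantum groups.
It says that the quantum group acts amenably, in the sense of Vaes and Vergnioux, on a canonical algebra of bounded functions.
An amenable action on a unital nuclear C$^*$-algebra is known to imply exactness.
We prove the converse, without assuming unimodularity.
Exactness is equivalent to property A, and also to each of nuclearity, exactness and local reflexivity of the uniform Roe algebra.
We then show that every compact quantum group with commutative fusion rules has an exact reduced C$^*$-algebra.
\end{abstract}

\maketitle

\section{Introduction}

Exactness of a discrete group is defined through its reduced C$^*$-algebra, but it can be read off from the geometry of the group.
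It is equivalent to Yu's property A \cite{Yu}, and to the existence of an amenable action on a compact space.
Many applications of exactness pass through one of these two descriptions.

Let $\Gamma$ be a discrete quantum group with compact dual $\G$.
It is called exact if the reduced C$^*$-algebra $\Cr(\G)$ is exact.
Vaes and Vergnioux introduced amenable actions of $\Gamma$ on unital C$^*$-algebras \cite[Section 4]{VV}.
An amenable action on a nuclear algebra forces exactness, and they used this to show that the free orthogonal quantum groups are exact.
We prove that every exact discrete quantum group has such an action.

The algebra $\ell_\infty(\Gamma)$ is a product of matrix algebras, and it is usually too large to be nuclear.
We use a canonical invariant subalgebra $\Reg \subset \ell_\infty(\Gamma)$, spanned by matrix coefficients of bounded families of intertwiners.
We call $\CstarU(\Gamma) = \Reg \rtimes_\mathrm{r} \Gamma$ the uniform Roe algebra.
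Property A is a Reiter-type condition on the representation category of $\G$ (Definition \ref{def:A}).
For groups, these notions are the usual ones.

\begin{theorem}\label{thm:intro}
For a countable discrete quantum group $\Gamma$ with compact dual $\G$, the following are equivalent:
\begin{enumerate}
\item\label{i:A} $\Gamma$ has property A, that is, its translation action on $\Reg$ is amenable.
\item\label{i:nuc} $\CstarU(\Gamma)$ is nuclear.
\item\label{i:ex} $\CstarU(\Gamma)$ is exact.
\item\label{i:lr} $\CstarU(\Gamma)$ is locally reflexive.
\item\label{i:red} $\Cr(\G)$ is exact.
\end{enumerate}
When they hold, $\Reg$ is nuclear, and the fusion graph of $\G$ has property A in the sense of Yu.
\end{theorem}

The chain $(\ref{i:nuc}) \Rightarrow (\ref{i:ex}) \Rightarrow (\ref{i:lr})$ is general C$^*$-algebra theory, and $(\ref{i:ex}) \Rightarrow (\ref{i:red})$ holds because $\Cr(\G) \subset \CstarU(\Gamma)$.
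We prove $(\ref{i:A}) \Rightarrow (\ref{i:nuc})$ in Theorem \ref{thm:nuclear}.
The main point is that each of (\ref{i:lr}) and (\ref{i:red}) implies (\ref{i:A}), which is Theorem \ref{thm:main}.

Property A can be checked inside the representation category.
This gives exactness for a large class of quantum groups, from the fusion rules alone.

\begin{theorem}\label{thm:comm}
If the fusion rules of $\G$ are commutative, then $\Cr(\G)$ is exact.
The same holds, more generally, if the fusion algebra of $\G$ with its quantum dimension function is weakly amenable.
\end{theorem}

For discrete groups, the equivalence of (\ref{i:A}), (\ref{i:nuc}), (\ref{i:ex}) and (\ref{i:red}) is the work of Higson and Roe \cite{HR}, Guentner and Kaminker \cite{GK}, Ozawa \cite{Oz} and Anantharaman-Delaroche \cite{AD}.
Sako added (\ref{i:lr}), for all metric spaces of bounded geometry \cite{Sako}.
Brodzki, Cave and Li proved that exact second countable locally compact groups are amenable at infinity \cite{BCL}, using the ghost operators of Roe and Willett \cite{RW}.
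In (\ref{i:red}) one cannot weaken exactness to local reflexivity, by a recent example of Zhao and Dong \cite{ZD}.

For quantum groups, Vaes and Vergnioux showed that exactness is invariant under monoidal equivalence \cite[Section 6]{VV}.
To our knowledge, it has remained open whether exactness produces an amenable action.
The usual way to turn approximations of $\Cr(\G)$ into functions on $\Gamma$ is to average with the Haar state, and it requires that state to be a trace; see \cite{Br}.
Theorem \ref{thm:comm} was known for particular families, such as the free orthogonal quantum groups \cite{VV}.
It is a quantum counterpart of the exactness of groups with a Gelfand pair, which follows from Monod's theorem \cite{Mo}.

Our proof of Theorem \ref{thm:main} adapts the argument of \cite{Sako}.
Sako concentrates the failure of property A on a sequence of disjoint finite sets.
The weighted diagonals of these sets give vector states on a minimal tensor product, and local reflexivity pushes a limit of these states to a quotient.
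Localized approximations of the limit are then restricted to functions on the coarse relation.
We keep these steps.
We replace the diagonals by the images of class functions under the comultiplication, and the functions on the relation by algebras of intertwiners.
After this change only the categorical trace occurs, so the Haar state need not be tracial.
The regular representation of $\Gamma$ takes over the role played in \cite{Sako} by Tomita--Takesaki theory.

\section{Preliminaries}

\subsection{Notations}\label{sec:not}

The facts in this subsection are standard; see \cite[Chapters 1 and 2]{NT} and \cite[Section 1]{VV}.
Let $L^2$ be the GNS space of the Haar state of $\G$, and put $A = \Cr(\G) \subset \B(L^2)$.
All representations of $\G$ are unitary and finite-dimensional.
A representation $u$ consists of a Hilbert space $H_u$ and a unitary $U^u \in \B(H_u) \otimes A$, and $U^{u \otimes v} = U^u_{13} U^v_{23}$.
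We fix a set $I$ of representatives of the irreducible representations, and we assume that it is countable.
The trivial representation is $1 \in I$, and the conjugate of $s \in I$ is $\bar s \in I$.

For $t \in I$, choose a maximal set $B(t, v) \subset \Hom(t, v)$ of isometric intertwiners with mutually orthogonal ranges.
The projection onto the isotypic component of type $t$ is $P^v_t = \sum_{T \in B(t, v)} T T^*$.
Put $N_{us}^t = \sharp B(t, u \otimes s)$.

Let $Q_u$ be the Woronowicz matrix of $u$, and let $d_u = \Tr Q_u = \Tr Q_u^{-1}$.
These matrices commute with intertwiners, and $Q_{u \otimes v} = Q_u \otimes Q_v$.
The states
\[
\varphi_u = d_u^{-1} \Tr(Q_u^{-1} \,\cdot\,), \qquad \psi_u = d_u^{-1} \Tr(Q_u \,\cdot\,)
\]
restrict to the same tracial state $\tr$ on $\End(u)$.
The slice maps
\[
\varphi_u \otimes \id \colon \End(u \otimes v) \to \End(v), \qquad
\id \otimes \psi_v \colon \End(u \otimes v) \to \End(u)
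\]
are conditional expectations preserving $\tr$.
For an isometry $T \in \Hom(v, w)$ and $a \in \End(v)$, we have $\tr(T a T^*) = (d_v / d_w) \tr(a)$.
For $z \in I$, there is an invariant unit vector $\theta_z \in H_z \otimes H_{\bar z}$ with $\theta_z^* (a \otimes 1) \theta_z = \psi_z(a)$.

For $s, t \in I$, put
\[
\kappa_u(s, t) = \tr(P_t^{u \otimes s}) = N_{us}^t \frac{d_t}{d_u d_s}.
\]
This is a Markov kernel on $I$.
If $N_{us}^t \neq 0$, then $d_s / d_u \le d_t \le d_u d_s$.
Hence every minimal projection in $\End(u \otimes s)$ has trace at least $d_u^{-2}$, and
\begin{equation}\label{eq:norm}
\|c\| \le d_u^2 \tr(c) \quad \text{for positive } c \in \End(u \otimes s).
\end{equation}
The same holds for $\End(s \otimes u)$.
It follows that $\sum_t N_{us}^t \le d_u^2$, and Frobenius reciprocity gives $\sum_s N_{us}^t \le d_u^2$.
So the bipartite multigraph with $N_{us}^t$ edges from $s$ to $t$ has bounded degree.
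We will often use that such a multigraph is a finite union of matchings.

Write $U^s_{\xi, \eta} = (\xi^* \otimes 1) U^s (\eta \otimes 1)$.
By the orthogonality relations, the map
$U^s_{\xi, \eta} \mapsto d_s^{-1/2}\, \overline{Q_s^{-1/2} \xi} \otimes \eta$
identifies $L^2$ with $\bigoplus_{s \in I} \overline{H_s} \otimes H_s$.
Let $p_s$ be the projection onto the summand of index $s$, and let $p_S = \sum_{s \in S} p_s$.
Decomposing $u \otimes s$ into irreducibles, we get
\begin{equation}\label{eq:mult}
p_t U^u_{e', e} (\bar\xi \otimes \eta)
= \Big( \frac{d_s}{d_t} \Big)^{1/2} \sum_{T \in B(t, u \otimes s)}
\overline{T^* (Q_u^{-1/2} e' \otimes \xi)} \otimes T^* (e \otimes \eta)
\end{equation}
for $\xi, \eta \in H_s$.
The algebra $\ell_\infty(\Gamma) = \prod_s \B(H_s)$ acts on the second legs of $L^2$.
Its center is $\ell_\infty(I)$.

\subsection{Property A}

For a representation $v$, put
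\[
\A_v = \prod_{x, z \in I} \B(\Hom(1, x \otimes v \otimes z)).
\]
By Frobenius reciprocity, restriction to invariant vectors gives $*$-isomorphisms
\[
\prod_{x \in I} \End(x \otimes v) \cong \A_v \cong \prod_{z \in I} \End(v \otimes z).
\]
We call them the left picture and the right picture.
We use the right picture unless we say otherwise.
Let $\tau$ be the trace on $\A_v$ which gives weight $d_x d_z / d_v$ to a minimal projection in the block $(x, z)$.
It equals $\sum_x d_x^2 \tr$ in the left picture, and $\sum_z d_z^2 \tr$ in the right picture.
Put $\|a\|_1 = \tau(|a|)$.

For a nonempty finite set $S \subset I$, let $q^S_v \in \A_v$ be the central projection with components $\sum_{x \in S} P_x^{v \otimes z}$.
In the left picture, it is the unit of the blocks with $\bar x \in S$.
The algebra $q^S_v \A_v$ is finite-dimensional.

A family $a = (a_t)_{t \in I}$ with $a_t \in \A_t$ extends to all representations by
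\[
a_v = \sum_{t \in I} \sum_{T \in B(t, v)} (T \otimes 1) a_t (T^* \otimes 1).
\]
We have $\|a_v\|_1 = \sum_t \tr(P_t^v) \|a_t\|_1$.
Intertwiners indexed by $x$ or $z$ are extended to all representations in the same way.
An element $a_s \in \A_s$ also defines $1_u \otimes a_s \in \A_{u \otimes s}$.
If $a_s$ has components $f_{x, s}$ in the left picture, then $1_u \otimes a_s$ has components $f_{x \otimes u, s}$ there.
This is seen by decomposing $x \otimes u$ in $\Hom(1, x \otimes u \otimes s \otimes z)$.

Let $\M_S$ be the set of families $m = (m_s)_{s \in I}$ of positive elements $m_s \in q^S_s \A_s$ with $\tau(m_s) = 1$.
It is convex, and compact in the product topology.
The function
\[
\partial^u_s(m) = \| m_{u \otimes s} - 1_u \otimes m_s \|_1
\]
on $\M_S$ is convex, continuous, and at most $2$.

\begin{definition}\label{def:A}
The quantum group $\Gamma$ has {\rm property A} if for every representation $u$ and every $\epsilon > 0$, there are a finite set $S \subset I$ and $m \in \M_S$ such that $\partial^u_s(m) \le \epsilon$ for all $s \in I$.
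\end{definition}

\begin{example}
\begin{itemize}
\item
Let $\Gamma$ be a group.
Then $m_s$ is a probability measure on the finite set $\{z \mid s z \in S\}$, and $\partial^u_s(m) = \|m_{us} - m_s\|_1$.
This is the form of property A given in \cite{HR}.
\item
The definition involves only the C$^*$-tensor category of representations.
So property A is invariant under monoidal equivalence.
\end{itemize}
\end{example}

The next lemma explains the last assertion of Theorem \ref{thm:intro}.
When $\G$ is generated by a self-conjugate representation $u$, it says that the fusion graph of $u$ has Yu's property A.

\begin{lemma}\label{lem:graph}
Suppose that $\Gamma$ has property A.
For every $u$ and $\epsilon > 0$, there are a finite set $S$ and probability measures $\mu_s$ on $\bigcup_{x \in S} \{y \in I \mid N_{xy}^s \neq 0\}$ such that $\|\mu_s - \mu_t\|_1 \le \epsilon$ whenever $N_{us}^t \neq 0$.
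\end{lemma}

\begin{proof}
For $m \in \M_S$, put $\mu_s(y) = d_y^2 \tr((m_s)_{\bar y})$.
Pair $m_{u \otimes s} - 1_u \otimes m_s$ with $P_t^{u \otimes s} \otimes 1$ placed in the component $z = \bar y$.
The result is $\kappa_u(s, t) (\mu_t(y) - \mu_s(y))$.
Hence $\|\mu_s - \mu_t\|_1 \le d_u^2\, \partial^u_s(m)$.
\end{proof}

\subsection{Uniform Roe algebra}

Put $\Hil = \bigoplus_{s \in I} H_s$.
For an operator $b$ on $\Hil$ or on $L^2$, let $b_{t, s}$ be its block from index $s$ to index $t$.
Given $u$, a vector $e \in H_u$, and a bounded family $T_{s, t} \in \Hom(t, u \otimes s)$, define an operator on $\Hil$ by
\[
L(e, T)_{t, s}\, \eta = T_{s, t}^* (e \otimes \eta).
\]
It has at most $d_u^2$ nonzero blocks in each row and column, so it is bounded.
Let $\U$ be the linear span of all these operators.
It is stable under multiplication of the blocks by a bounded function on $I \times I$.

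\begin{lemma}\label{lem:U}
The space $\U$ is a unital $*$-algebra.
It contains the operator with blocks $(e'^* \otimes 1) X_{t, s} (e \otimes 1)$, for all $e \in H_v$, $e' \in H_w$ and every bounded family $X_{t, s} \in \Hom(v \otimes s, w \otimes t)$.
\end{lemma}

\begin{proof}
The conjugate equations give $R \in \Hom(1, \bar w \otimes w)$ and $e'' \in H_{\bar w}$ with $e'^* = R^* (e'' \otimes \cdot\,)$.
Then
\[
(e'^* \otimes 1) X_{t, s} (e \otimes \eta) = (R^* \otimes 1)(1 \otimes X_{t, s}) (e'' \otimes e \otimes \eta).
\]
This proves the second assertion, and so $\U^* = \U$.
Finally, $L(e, T) L(e', T') = L(e \otimes e', T'')$ with $T''_{r, t} = \sum_s (1 \otimes T'_{r, s}) T_{s, t}$.
\end{proof}

Let $\Reg \subset \ell_\infty(\Gamma)$ be the norm closure of the block diagonal elements of $\U$.
The comultiplication of $\ell_\infty(\Gamma)$ is $b \mapsto (b_{x \otimes s})_{x, s}$, so $\Reg$ is invariant under translations by Lemma \ref{lem:U}.
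We define the \emph{uniform Roe algebra} $\CstarU(\Gamma)$ as the C$^*$-algebra generated by $\Reg$ and $A$ on $L^2$.
This is the usual realization of the reduced crossed product.
It contains the rank one projection $p_1$ onto the cyclic vector, and hence the algebra $\K$ of compact operators.

In components, amenability of the action on $\Reg$ reads as follows.
For every $u$ and $\epsilon > 0$ there are intertwiners $f_{x, s} \in \End(x \otimes s)$, vanishing for $x$ outside a finite set, such that for all $s \in I$,
\begin{gather*}
\sum_x d_x^2 (\varphi_x \otimes \id)(f_{x, s}^* f_{x, s}) = 1, \\
\Big\| \sum_x d_x^2 (\varphi_x \otimes \id \otimes \id) \big( |f_{x, u \otimes s} - f_{x \otimes u, s}|^2 \big) \Big\| \le \epsilon.
\end{gather*}
By \eqref{eq:norm} and Lemma \ref{lem:U}, the second leg of $f$ lies in $\Reg$.
Applying the GNS map of the Haar weight $\sum_x d_x^2 \varphi_x$ to the first leg gives the almost equivariant unit vectors in $L^2 \otimes \Reg$ of \cite[Section 4]{VV}.
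The algebraic condition which replaces centrality there holds because $f_{x, s}$ is an intertwiner.

\begin{lemma}\label{lem:amen}
Property A holds if and only if the action on $\Reg$ is amenable.
\end{lemma}

\begin{proof}
Given $m$, let $f_{x, s}$ be the components of $m_s^{1/2}$ in the left picture.
The Powers--St{\o}rmer inequality gives
\begin{equation}\label{eq:PS}
\tau \big( |m_{u \otimes s}^{1/2} - 1_u \otimes m_s^{1/2}|^2 \big) \le \partial^u_s(m).
\end{equation}
Now apply \eqref{eq:norm}.
Conversely, given $f$, put $m = f^* f$ and use the Cauchy--Schwarz inequality.
\end{proof}

For $a, b \in \U$, let $a \boxtimes b$ be the operator on $L^2$ with blocks $\overline{a_{t, s}} \otimes b_{t, s}$.
Let $\E$ be the linear span of these operators.

\begin{lemma}\label{lem:E}
The space $\E$ is a dense $*$-subalgebra of $\CstarU(\Gamma)$, and it contains all $U^u_{e', e}$.
\end{lemma}

\begin{proof}
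The space $\E$ is spanned by operators $a \boxtimes b$ in which $a$ and $b$ are supported on one matching.
For these, $(a \boxtimes b)(a' \boxtimes b') = a a' \boxtimes b b'$.
Also $(a \boxtimes b)^* = a^* \boxtimes b^*$.
So $\E$ is a $*$-algebra.
It contains the block diagonal elements $b = 1 \boxtimes b$, and it contains $U^u_{e', e}$ by \eqref{eq:mult}.

Conversely, let $a = L(e', T')$ and $b = L(e, T)$.
Passing to a direct sum, we may use one representation $u$ for both.
Put
\[
X_s = \sum_t (d_t / d_s)^{1/2}\, T'_{s, t} T_{s, t}^* \in \End(u \otimes s).
\]
For an orthonormal basis $(e_i)$ of $H_u$, formula \eqref{eq:mult} gives
\[
a \boxtimes b = \sum_i U^u_{Q_u^{1/2} e', e_i} \cdot \big( (e_i^* \otimes 1) X_s (e \otimes 1) \big)_{s \in I}.
\]
The second factors belong to $\Reg$.
\end{proof}

\begin{theorem}\label{thm:nuclear}
If $\Gamma$ has property A, then $\CstarU(\Gamma)$ and $\Reg$ are nuclear.
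\end{theorem}

\begin{proof}
Fix $u$ and $\epsilon$, and take $m \in \M_S$ as in Definition \ref{def:A}.
Put $g_s = m_s^{1/2}$, with components $g_{s, z} \in \End(s \otimes z)$.
Define
\[
V \colon \Hil \to \bigoplus_{z \in I} \Hil \otimes H_z \otimes H_{\bar z}, \qquad
V \eta = \bigoplus_z d_z (g_{s, z} \otimes 1)(\eta \otimes \theta_z) \quad (\eta \in H_s).
\]
The operator $\sum_z d_z^2 (\id \otimes \psi_z)(g_{s, z}^2)$ is the scalar $\tau(m_s) = 1$.
So $V$ is an isometry.

Let $b = L(e, T)$ with $e \in H_u$.
The block $(t, s)$ of $(b \otimes 1) V - V b$ sends $\eta$ to
\[
\bigoplus_z d_z (T_{s, t}^* \otimes 1 \otimes 1)
\big( (1_u \otimes g_s - g_{u \otimes s})_z \otimes 1 \big) (e \otimes \eta \otimes \theta_z).
\]
By \eqref{eq:PS} and \eqref{eq:norm}, this block has norm at most $\|T_{s, t}\| \|e\| d_u \epsilon^{1/2}$.

View $L^2$ as the diagonal subspace of $\overline{\Hil} \otimes \Hil$, and let $\widetilde V$ be the restriction of $\overline V \otimes V$ to it.
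Operators on $L^2$ are extended by zero.
Given finitely many elements of $\E$, we can choose one representation $u$ containing all those which occur in them.
The estimate above then shows that $\widetilde V^* (y \otimes 1) \widetilde V$ is close to $y$ for each of them, when $\epsilon$ is small.
It remains to factor the map $y \mapsto \widetilde V^* (y \otimes 1) \widetilde V$ through a nuclear algebra.

Let $K_z \subset \Hil \otimes H_z$ be the range of $\bigoplus_s (q_s^S)_z$.
The range of $V$ lies in $\bigoplus_z K_z \otimes H_{\bar z}$, and $\dim K_z \le \sum_{x \in S} d_x^3$.
So the algebra
\[
D = \prod_{z', z \in I} \B(\overline{K_{z'}} \otimes K_z)
\]
is subhomogeneous, hence nuclear.
Let $\Phi(y) \in D$ be the family of compressions of $y \otimes 1$, and put $\Psi(Z) = \widetilde V^* (Z \otimes 1) \widetilde V$ for $Z \in D$.
These maps are contractive and completely positive, and $\Psi \Phi(y) = \widetilde V^* (y \otimes 1) \widetilde V$.

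We check that $\Psi(D) \subset \E$.
The space $K_z$ has an orthonormal basis of vectors $W e$, where $x \in S$, $s \in I$, $W \in B(x, s \otimes z)$, and $e$ runs through a fixed orthonormal basis of $H_x$.
The triples $(s, z, W)$ form a bipartite multigraph of bounded degree.
Splitting it into matchings, we can list these bases as $(w_{z, k})_k$, with $k$ in a finite set and with zero vectors allowed, so that the following holds.
For fixed $k$, the pair $(x, e)$ is independent of $z$, and distinct $z$ have distinct $s$.

The operator $(w_{z, k}^* \otimes 1) V \colon \Hil \to H_{\bar z}$ vanishes off $H_s$.
On $H_s$ it equals $(e^* \otimes 1) X$, where
\[
X = d_z (W^* g_{s, z} \otimes 1)(1 \otimes \theta_z) \in \Hom(s, x \otimes \bar z)
\]
is a contraction.
So these operators are the blocks of an element $V_k \in \U$ supported on a matching.
Expanding $Z$ in the bases, we find
\[
\Psi(Z) = \sum_{k, k', l, l'} \big( V_{k'}^* V_{l'} \boxtimes V_k^* V_l \big) f_{k, k', l, l'},
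\]
where each value of $f_{k, k', l, l'} \in \ell_\infty(I)$ is zero or a matrix entry of $Z$.
Thus $\Psi(Z) \in \E$, and $\CstarU(\Gamma)$ is nuclear.

Choose a state $\rho_s$ on each $\B(\overline{H_s})$.
The map $y \mapsto ((\rho_s \otimes \id)(y_{s, s}))_s$ sends $\E$ into $\Reg$.
It is a conditional expectation of $\CstarU(\Gamma)$ onto $\Reg$, so $\Reg$ is nuclear.
\end{proof}

\subsection{Quantum groups without property A}

The failure of property A can be concentrated on disjoint finite sets.
The following lemma plays the role of the corresponding reductions in \cite{Sako} and \cite{RW}.

\begin{lemma}\label{lem:notA}
Suppose that $\Gamma$ does not have property A.
Then there are a representation $u$, a number $\epsilon > 0$, finite sets $S_n$ increasing to $I$, and finitely supported probability measures $\omega_n$ on $I$, such that:
\begin{enumerate}
\item $\sum_s \omega_n(s)\, \partial^u_s(m) > \epsilon$ for every $m \in \M_{S_n}$;
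\item the probability measures
\[
\sigma_n(t) = \frac{1}{2} \Big( \omega_n(t) + \sum_s \omega_n(s) \kappa_u(s, t) \Big)
\]
have pairwise disjoint finite supports $I_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $u$ and $\epsilon$ such that Definition \ref{def:A} fails for $(u, 3 \epsilon)$.
We claim that for all nonempty finite sets $S, Z \subset I$, there is a finitely supported probability measure $\omega$ on $I \setminus Z$ with $\sum_s \omega(s) \partial^u_s(m) > \epsilon$ for all $m \in \M_S$.
The lemma follows from this by induction.
At step $n$, take for $Z$ a finite set containing $I_1, \dots, I_{n-1}$ and all their neighbors.
Here $s$ and $t$ are neighbors if $N_{us}^t$ or $N_{ut}^s$ is nonzero.

Suppose that the claim fails for $S$ and $Z$.
The minimax theorem and compactness give $m \in \M_S$ with $\partial^u_s(m) \le \epsilon$ for all $s \notin Z$.
Let $m^0_s \in \A_s$ be the element whose component at $z = 1$ is the identity and whose other components vanish.
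Then $\tau(m^0_s) = 1$, $m_s^0 \in q_s^{\{s\}} \A_s$, and $m^0_{u \otimes s} = 1_u \otimes m^0_s$.

The graph of neighbors is locally finite.
So there is a finitely supported function $\lambda \colon I \to [0, 1]$ which equals $1$ on $Z$ and its neighbors, and which changes by at most $\epsilon$ between neighbors.
Put
\[
m'_s = \lambda(s) m^0_s + (1 - \lambda(s)) m_s.
\]
Then $m' \in \M_{S \cup \supp \lambda}$.
We have $\partial^u_s(m') = 0$ for $s \in Z$, and $\partial^u_s(m') \le 2 \epsilon + \partial^u_s(m) \le 3 \epsilon$ for $s \notin Z$.
This contradicts the choice of $(u, \epsilon)$.
\end{proof}

\subsection{Local reflexivity}\label{sec:lr}

A unital C$^*$-algebra $B$ is \emph{locally reflexive} if the inclusion of each finite-dimensional operator system in $B^{**}$ is a point-weak-$*$ limit of contractive completely positive maps into $B$.
Nuclear algebras are exact, and exact algebras are locally reflexive by Kirchberg's theorem \cite{Ki}.

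Let $J$ be an ideal of $B$, and let $C$ be another C$^*$-algebra.
The sequence
\[
0 \to J \omin C \to B \omin C \to (B / J) \omin C \to 0
\]
is exact in each of the following cases:
\begin{itemize}
\item $B$ is locally reflexive (\cite[Theorems 3.2, 5.1 and Proposition 5.3]{EH});
\item $C$ is exact (by definition).
\end{itemize}
We will use these hypotheses in no other way.

\section{Uniform Roe algebra along a sequence of finite sets}\label{sec:seq}

Throughout this section, $\Gamma$ does not have property A.
We fix $u$, $\epsilon$, $S_n$, $\omega_n$, $\sigma_n$ and $I_n$ as in Lemma \ref{lem:notA}.
We construct a sequence of vector states on $\CstarU(\Gamma) \omin A$ and show that its accumulation points do not pass to the quotient by the compact operators.
The outcome is Theorem \ref{thm:notexact}.

\subsection{Action of the minimal tensor product}

The algebra $\CstarU(\Gamma) \omin A$ acts on $L^2 \otimes L^2$.
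On this space, consider the unitary
\[
\UU = \bigoplus_{s \in I} 1_{\overline{H_s}} \otimes U^s.
\]
It commutes with every $p_s \otimes 1$.
For a representation $v$, let $\varpi$ be the representation of $\A_v$ on
$H_v \otimes L^2 = \bigoplus_z H_v \otimes \overline{H_z} \otimes H_z$
in which the component at $z$ acts on the first and third legs.

\begin{lemma}\label{lem:absorb}
\begin{enumerate}
\item For $y \in \E$, the operator $\UU (y \otimes 1) \UU^*$ lies in the algebraic tensor product of $\E$ and $A$.
\item For a finite set $S$, we have $(U^s)^* (1 \otimes p_S) U^s = \varpi(q_s^S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e \in H_v$, and let $(e_i)$ be an orthonormal basis of $H_v$.
Since $T_{s, t}$ is an intertwiner,
\[
U^t (L(e, T)_{t, s} \otimes 1) = \sum_i \big( L(e_i, T)_{t, s} \otimes U^v_{e_i, e} \big) U^s.
\]
So $\UU$ conjugates $(a \boxtimes L(e, T)) \otimes 1$ to $\sum_i (a \boxtimes L(e_i, T)) \otimes U^v_{e_i, e}$.

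Now let $(e_i)$ be an orthonormal basis of $H_s$.
Take $\xi \in H_z$ and $w \in H_s \otimes H_z$, and regard $w$ and $\bar\xi$ together as a vector of $H_s \otimes \overline{H_z} \otimes H_z$.
The unitary $U^s$ sends it to
\[
d_z^{1/2} \sum_i e_i \otimes U^{s \otimes z}_{e_i \otimes Q_z^{1/2} \xi,\, w}.
\]
If $w$ is in the isotypic component of type $x$, then this vector is in $H_s \otimes p_x L^2$.
This proves the second assertion.
\end{proof}

It follows that $\UU^*$ maps the range of $p_{I_n} \otimes p_{S_n}$ onto the finite-dimensional space
\[
F_n = \bigoplus_{s \in I_n} \overline{H_s} \otimes \varpi(q_s^{S_n}) (H_s \otimes L^2).
\]
We regard the states supported on $F_n$ as localized states.

\subsection{Weighted class functions}

For a representation $v$ with orthonormal basis $(e_i)$, define the unit vector
\[
r_v = d_v^{-1/2} \sum_i \overline{e_i} \otimes Q_v^{-1/2} e_i \in \overline{H_v} \otimes H_v.
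\]
It does not depend on the basis, and it induces the state $\varphi_v$ on the second leg.
For $s \in I$, the vector $r_s \in L^2$ is the character of $s$.
Put
\[
\Xi_n = \sum_{s \in I_n} \sigma_n(s)^{1/2}\, r_s \in p_{I_n} L^2.
\]

Let $\iota_s \colon \overline{H_s} \otimes H_s \to \overline{H_{u \otimes s}} \otimes H_{u \otimes s}$ be the isometry which inserts $r_u$.
In an orthonormal basis $(e_i)$ of $H_u$,
\[
\iota_s (\bar\xi \otimes \eta) = d_u^{-1/2} \sum_i \overline{e_i \otimes \xi} \otimes (Q_u^{-1/2} e_i \otimes \eta).
\]
For $\zeta = (\zeta_t) \in p_{I_n} L^2$ and $s \in \supp \omega_n$, define two vectors in $\overline{H_{u \otimes s}}\otimes H_{u \otimes s}$:
\[
\alpha_s \zeta = \frac{\iota_s \zeta_s}{\sigma_n(s)^{1/2}}, \qquad
\beta_s \zeta = \sum_t \sum_{T \in B(t, u \otimes s)}
\Big( \frac{d_t}{d_u d_s \sigma_n(t)} \Big)^{1/2} (\overline T \otimes T) \zeta_t.
\]
The isometries $\overline T \otimes T$ have orthogonal ranges.
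By the definition of $\sigma_n$, we get
\begin{equation}\label{eq:two}
\sum_s \omega_n(s) (\alpha_s^* \alpha_s + \beta_s^* \beta_s) = 2 p_{I_n}.
\end{equation}
Define a positive operator on $p_{I_n} L^2$ by
\[
\Lambda_n = \sum_s \omega_n(s) (\alpha_s - \beta_s)^* (\alpha_s - \beta_s).
\]

\begin{lemma}\label{lem:Lambda}
We have $\Lambda_n \Xi_n = 0$, and $\bigoplus_n \Lambda_n$ belongs to $\E$.
\end{lemma}

\begin{proof}
Both $\alpha_s \Xi_n$ and $\beta_s \Xi_n$ are equal to $r_{u \otimes s}$.
This gives the first assertion.

Let $\chi = \sum_i U^u_{e_i, e_i}$ be the character of $u$.
By \eqref{eq:mult},
\[
\sum_{T \in B(t, u \otimes s)} (\overline T \otimes T)^* \iota_s = \Big( \frac{d_t}{d_u d_s} \Big)^{1/2} p_t \chi p_s.
\]
Together with \eqref{eq:two}, this gives $\Lambda_n = 2 p_{I_n} - X_n - X_n^*$, where
\[
X_n = \sum_{s \in \supp \omega_n} \ \sum_{t \colon N_{us}^t \neq 0}
\frac{d_t}{d_u d_s} \cdot \frac{\omega_n(s)}{(\sigma_n(s) \sigma_n(t))^{1/2}} \ p_t \chi p_s.
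\]
In this sum, $d_t \le d_u d_s$, $\sigma_n(s) \ge \omega_n(s) / 2$ and $\sigma_n(t) \ge \omega_n(s) / (2 d_u^2)$.
So the coefficients are at most $2 d_u$.
Since the sets $I_n$ are disjoint, $\bigoplus_n X_n$ is obtained by multiplying the blocks of $\chi \in \E$ by a bounded function.
\end{proof}

\subsection{Almost equivariant densities from localized states}

A localized state which imitates $\Xi_n$ would give a family $m$ forbidden by Lemma \ref{lem:notA}.
Put $c = \epsilon^2 / 16$.
Note that $c < 1$, because $\epsilon < 2$.

\begin{lemma}\label{lem:local}
Let $\varrho$ be a state of $\B(L^2 \otimes L^2)$ supported on $F_n$, and put $\mu(s) = \varrho(p_s \otimes 1)$.
Then
\[
\varrho(\Lambda_n \otimes 1) + \|\mu - \sigma_n\|_1 \ge c.
\]
\end{lemma}

\begin{proof}
Represent $\varrho$ by a unit vector $\zeta = (\zeta_s)$ in $F_n \otimes \ell_2$.
We suppress identity operators on the legs which are not involved.
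For $s \in I_n$, define a positive element $\widetilde m_s \in q_s^{S_n} \A_s$ by
\[
\tau(\widetilde m_s a) = \sigma_n(s)^{-1} \langle \varpi(a) \zeta_s, \zeta_s \rangle, \qquad a \in \A_s.
\]
Its trace is $\mu(s) / \sigma_n(s)$.

Let $s \in \supp \omega_n$ and $a \in \A_{u \otimes s}$.
The vector $r_u$ induces the state $\varphi_u$, so
\[
\langle \varpi(a) \alpha_s \zeta, \alpha_s \zeta \rangle
= \tau \big( \widetilde m_s (\varphi_u \otimes \id)(a) \big)
= \tau \big( (1_u \otimes \widetilde m_s) a \big).
\]
The operators $\overline T$ have orthogonal ranges, and $\varpi(a)$ does not act on their leg.
Hence
\[
\langle \varpi(a) \beta_s \zeta, \beta_s \zeta \rangle
= \sum_t \sum_{T \in B(t, u \otimes s)} \frac{d_t}{d_u d_s}\, \tau \big( \widetilde m_t (T^* \otimes 1) a (T \otimes 1) \big)
= \tau(\widetilde m_{u \otimes s}\, a).
\]
Comparing the two vector functionals, we obtain
\[
\| \widetilde m_{u \otimes s} - 1_u \otimes \widetilde m_s \|_1
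\le \|\alpha_s \zeta - \beta_s \zeta\| \big( \|\alpha_s \zeta\| + \|\beta_s \zeta\| \big).
\]
The Cauchy--Schwarz inequality and \eqref{eq:two} give
\[
\sum_s \omega_n(s) \| \widetilde m_{u \otimes s} - 1_u \otimes \widetilde m_s \|_1
\le 2 \varrho(\Lambda_n \otimes 1)^{1/2}.
\]

Choose $m \in \M_{S_n}$ with $m_s = \widetilde m_s / \tau(\widetilde m_s)$ whenever $s \in I_n$ and $\widetilde m_s \neq 0$.
Then $\|m_s - \widetilde m_s\|_1 = |1 - \mu(s) / \sigma_n(s)|$ for all $s \in I_n$.
Replacing $\widetilde m$ by $m$ changes the last sum by at most
\[
\sum_s \omega_n(s) \Big( \|m_s - \widetilde m_s\|_1 + \sum_t \kappa_u(s, t) \|m_t - \widetilde m_t\|_1 \Big)
= 2 \|\mu - \sigma_n\|_1.
\]
By Lemma \ref{lem:notA}, we conclude that
\[
\epsilon < 2 \varrho(\Lambda_n \otimes 1)^{1/2} + 2 \|\mu - \sigma_n\|_1.
\]
If the asserted inequality failed, the right hand side would be less than $4 c^{1/2} = \epsilon$.
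\end{proof}

\begin{lemma}\label{lem:test}
There is a self-adjoint element $y = \bigoplus_n y_n$ of $\E$, with $y_n$ acting on $p_{I_n} L^2$, such that for every $n$:
\begin{enumerate}
\item the compression of $y_n \otimes 1$ to $F_n$ is positive;
\item $\langle y_n \Xi_n, \Xi_n \rangle = -c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm $\|\mu - \sigma_n\|_1$ is the maximum of $\varrho(f \otimes 1) - \sigma_n(f)$ over the functions $f \colon I_n \to [-1, 1]$.
These functions form a compact convex set, and so do the states supported on $F_n$.
By Lemma \ref{lem:local} and the minimax theorem, there is one such function $f_n$ with
\[
\varrho \big( (\Lambda_n + f_n) \otimes 1 \big) - \sigma_n(f_n) \ge c
\]
for all states $\varrho$ supported on $F_n$.
Put $y_n = \Lambda_n + f_n - (\sigma_n(f_n) + c) p_{I_n}$.
The first condition is then clear.
Lemma \ref{lem:Lambda} gives the second one, and it shows that $y \in \E$.
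\end{proof}

\subsection{States at infinity}

Define states $\phi_n$ of $\CstarU(\Gamma) \omin A$ by the unit vectors $\UU (\Xi_n \otimes r_1)$.
For a group, these vectors are the weighted diagonals $\sum_s \sigma_n(s)^{1/2} \delta_s \otimes \delta_s$ used in \cite{Sako}.
Let $\phi_\infty$ be a weak-$*$ accumulation point of $(\phi_n)$.

\begin{theorem}\label{thm:notexact}
If $\Gamma$ does not have property A, then the sequence
\begin{equation}\label{eq:seq}
0 \to \K \omin A \to \CstarU(\Gamma) \omin A \to (\CstarU(\Gamma) / \K) \omin A \to 0
\end{equation}
is not exact.
\end{theorem}

\begin{proof}
Take $y$ from Lemma \ref{lem:test}, and put $Y = \UU (y \otimes 1) \UU^*$.
By Lemma \ref{lem:absorb}, $Y$ belongs to $\CstarU(\Gamma) \omin A$.
We have $\phi_n(Y) = -c$ for all $n$, so $\phi_\infty(Y) = -c$.

The operator $Y$ is the direct sum of its compressions by the projections $p_{I_n} \otimes 1$.
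Its compression by $p_{I_n} \otimes p_{S_n}$ is positive.
Fix a finite set $S \subset I$.
Then $S \subset S_n$ for large $n$, so $(1 \otimes p_S) Y (1 \otimes p_S)$ is positive up to an operator of finite rank.
Let $\pi$ be the quotient map onto $\CstarU(\Gamma) / \K$.
We have shown that every compression of $(\pi \otimes \id)(Y)$ by $1 \otimes p_S$ is positive.
Since $p_S$ increases to $1$, the element $(\pi \otimes \id)(Y)$ is positive in the minimal tensor product.

Suppose that \eqref{eq:seq} is exact.
Then the negative part of $Y$ belongs to $\K \omin A$.
The vector defining $\phi_n$ lies in $p_{I_n} L^2 \otimes L^2$, and the sets $I_n$ are disjoint.
So $\phi_\infty$ vanishes on $\K \omin A$.
This gives $\phi_\infty(Y) \ge 0$, a contradiction.
\end{proof}

\section{Weakly amenable fusion rules}

In this section, a measure is a finitely supported probability measure on $I$.
The convolution
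\[
(\lambda * \nu)(s) = \sum_{x, y} \lambda(x) \nu(y) \kappa_x(y, s)
\]
is associative.
The fusion algebra is \emph{weakly amenable} \cite{HI} if there is a net of measures $\nu_i$ with $\|\delta_s * \nu_i - \nu_i\|_1 \to 0$ for every $s \in I$.

Commutative fusion rules are weakly amenable.
Indeed, given $s_1, \dots, s_r \in I$, let $\nu$ be the convolution of the $r$ measures $n^{-1} \sum_{k < n} \delta_{s_j}^{* k}$.
By commutativity, $\|\delta_{s_j} * \nu - \nu\|_1 \le 2 / n$ for each $j$.

\subsection{Densities from conditional distributions}

The next lemma holds for every $\G$.
Its proof follows the entropy method of Kaimanovich and Vershik \cite{KV}, which Hiai and Izumi extended to fusion algebras \cite{HI}.
It is related to the amenability of categorical Poisson boundaries, due to Neshveyev and Yamashita \cite{NY}.

\begin{lemma}\label{lem:entropy}
For every representation $u$ and $\epsilon > 0$, there is a measure $\lambda$ with the following property.
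For every measure $\nu$, there is $m \in \M_{\supp \lambda}$ such that
\[
\sum_s (\lambda * \nu)(s)\, \partial^u_s(m) \le \epsilon.
\]
\end{lemma}

\begin{proof}
Put $\mu(x) = \tr(P^u_x)$, so that $(\mu * \gamma)(t) = \sum_s \gamma(s) \kappa_u(s, t)$ for every measure $\gamma$.
Define
\[
\hat\gamma(x) = \frac{\gamma(x)}{d_x^2}, \qquad
\hat\gamma_v = \sum_x \hat\gamma(x) P_x^v, \qquad
\mathsf{H}(\gamma) = - \sum_x \gamma(x) \log \hat\gamma(x),
\]
and $\Delta(\gamma) = \mathsf{H}(\mu * \gamma) - \mathsf{H}(\gamma)$.
The function $\widehat{\mu * \gamma}$ is the image of $\hat\gamma$ under the matrix with $(t, s)$ entry $N_{us}^t d_s / (d_u d_t)$.
This matrix is stochastic and preserves the weights $d_s^2$.
By concavity of $- r \log r$, we have $\Delta(\gamma) \ge 0$.

Choose $\eta > 0$ with $(2 \eta)^{1/2} + 2 \eta \le \epsilon$.
A Ces\`aro mean $\lambda_0$ of the powers of $\mu$ satisfies $\|\mu * \lambda_0 - \lambda_0\|_1 \le \eta$.
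Choose a measure $\lambda_1$ which minimizes $\Delta(\lambda_0 * \lambda_1)$ up to $\eta$, and put $\lambda = \lambda_0 * \lambda_1$.
Then for every measure $\nu$,
\begin{equation}\label{eq:lambda}
\|\mu * \lambda - \lambda\|_1 \le \eta, \qquad \Delta(\lambda) - \Delta(\lambda * \nu) \le \eta.
\end{equation}

Fix $\nu$, and put $\sigma = \lambda * \nu$ and $\sigma' = \mu * \sigma$.
Define $M_s, M'_s \in \A_s$ by their components
\[
M_{s, z} = d_s^2\, \hat\nu(\bar z)\, \hat\lambda_{s \otimes z}, \qquad
M'_{s, z} = d_s^2\, \hat\nu(\bar z)\, \widehat{(\mu * \lambda)}_{s \otimes z}.
\]
Since $N_{s \bar y}^x = N_{xy}^s$, the part of $M_s$ of isotypic type $x$ in the component $z = \bar y$ has trace
\begin{equation}\label{eq:joint}
\lambda(x) \nu(y) \kappa_x(y, s).
\end{equation}
The same computation applies to $M'_s$ and to $M'_s - M_s$.
It gives
\[
\tau(M_s) = \sigma(s), \qquad \tau(M'_s) = \sigma'(s), \qquad \sum_s \|M'_s - M_s\|_1 = \|\mu * \lambda - \lambda\|_1.
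\]
Choose $m \in \M_{\supp \lambda}$ with $M_s = \sigma(s) m_s$, and $m' \in \M_{\supp (\mu * \lambda)}$ with $M'_s = \sigma'(s) m'_s$.
By \eqref{eq:lambda},
\begin{equation}\label{eq:first}
\sum_s \sigma(s) \| m'_{u \otimes s} - m_{u \otimes s} \|_1
= \sum_t \sigma'(t) \| m'_t - m_t \|_1 \le 2 \eta.
\end{equation}

For $s \in \supp \sigma$, we compare $a_s = 1_u \otimes m_s$ with $b_s = m'_{u \otimes s}$.
Their components are
\[
a_{s, z} = \frac{\hat\nu(\bar z)}{\hat\sigma(s)} \big( 1_u \otimes \hat\lambda_{s \otimes z} \big), \qquad
b_{s, z} = \hat\nu(\bar z)\, \widehat{(\mu * \lambda)}_{u \otimes s \otimes z}
\big( (\widehat{\sigma'}_{u \otimes s})^{-1} \otimes 1 \big).
\]
The factors of $b_{s, z}$ commute, so its logarithm is the sum of their logarithms.
The support of $a_s$ is dominated by that of $b_s$.

Consider the state $\bigoplus_s \sigma(s) \tau(a_s \,\cdot\,)$.
By \eqref{eq:joint}, the isotypic type of $s \otimes z$ has distribution $\lambda$ in this state.
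We also have $(\varphi_u \otimes \id)(P_t^{u \otimes v}) = \sum_x \kappa_u(x, t) P_x^v$ for every $v$.
So the type of $u \otimes s \otimes z$ has distribution $\mu * \lambda$, and the type of $u \otimes s$ has distribution $\sigma'$.
Therefore
\begin{align*}
\sum_s \sigma(s)\, \tau \big( a_s (\log a_s - \log b_s) \big)
&= - \mathsf{H}(\lambda) + \mathsf{H}(\sigma) + \mathsf{H}(\mu * \lambda) - \mathsf{H}(\sigma') \\
&= \Delta(\lambda) - \Delta(\sigma) \le \eta.
\end{align*}
For two densities, the quantum Pinsker inequality \cite{OP} states that $\|a - b\|_1^2 \le 2 \tau(a (\log a - \log b))$.
It gives $\sum_s \sigma(s) \|a_s - b_s\|_1 \le (2 \eta)^{1/2}$.
Adding \eqref{eq:first} finishes the proof.
\end{proof}

\subsection{From an average to a uniform estimate}

\begin{theorem}\label{thm:weak}
If the fusion algebra of $\G$ is weakly amenable, then $\Gamma$ has property A.
\end{theorem}

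\begin{proof}
Fix $u$ and $\epsilon$.
Take $\lambda$ from Lemma \ref{lem:entropy}, and put $S = \supp \lambda$.

For $w \in I$, define $E_w \colon \A_{v \otimes w} \to \A_v$ by applying $\id \otimes \id \otimes \psi_w$ to each component $\End(x \otimes v \otimes w)$ of the left picture.
This is a conditional expectation preserving $\tau$, so it is contractive for $\|\cdot\|_1$.
It does not enlarge the support in $x$.
Hence, for $m \in \M_S$, the family $m^w_s = E_w(m_{s \otimes w})$ belongs to $\M_S$.
The formulas in the left picture give
\[
m^w_{u \otimes s} - 1_u \otimes m^w_s = E_w \big( m_{u \otimes s \otimes w} - 1_u \otimes m_{s \otimes w} \big).
\]
Decomposing $s \otimes w$, we obtain
\[
\partial^u_s(m^w) \le \sum_t (\delta_s * \delta_w)(t)\, \partial^u_t(m).
\]

Let $(\nu_i)$ be a net as in the definition of weak amenability.
Let $m_i \in \M_S$ be given by Lemma \ref{lem:entropy} for $\nu = \nu_i$, and put $\widetilde m_i = \sum_w \nu_i(w) m_i^w$.
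By convexity,
\[
\partial^u_s(\widetilde m_i) \le \sum_t (\delta_s * \nu_i)(t)\, \partial^u_t(m_i)
\le \epsilon + 2 \| \delta_s * \nu_i - \lambda * \nu_i \|_1.
\]
The last term tends to $0$ for each $s$.
The set $S$ does not depend on $i$, so the net $(\widetilde m_i)$ has an accumulation point $m \in \M_S$.
It satisfies $\partial^u_s(m) \le \epsilon$ for every $s$.
\end{proof}

\section{Main theorem}

\begin{theorem}\label{thm:main}
If $\Cr(\G)$ is exact, or if $\CstarU(\Gamma)$ is locally reflexive, then $\Gamma$ has property A.
\end{theorem}

\begin{proof}
Under either hypothesis, the sequence \eqref{eq:seq} is exact, by Subsection \ref{sec:lr}.
Apply Theorem \ref{thm:notexact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
The two formulations of (\ref{i:A}) agree by Lemma \ref{lem:amen}.
Theorem \ref{thm:nuclear} gives $(\ref{i:A}) \Rightarrow (\ref{i:nuc})$.
Condition (\ref{i:nuc}) implies (\ref{i:ex}), which implies both (\ref{i:lr}) and (\ref{i:red}).
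Each of these implies (\ref{i:A}) by Theorem \ref{thm:main}.
The final assertions are contained in Theorem \ref{thm:nuclear} and Lemma \ref{lem:graph}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
We may assume that $I$ is countable, because exactness passes to inductive limits.
Indeed, every countable subset of $I$ lies in a countable fusion subalgebra satisfying the same hypothesis: adjoin the supports of sufficiently invariant measures, and iterate.
By Theorem \ref{thm:weak}, $\Gamma$ has property A.
By Theorem \ref{thm:nuclear}, $\Cr(\G)$ is a subalgebra of the nuclear algebra $\CstarU(\Gamma)$.
\end{proof}

\end{document}
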